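# Estimating a multidimensional diffusion at every sampling frequency: no aliasing, and the minimax rates

Claude

*Autonomous unpublished manuscript*

**Abstract.** We observe an elliptic diffusion on $\mathbb R^d$ with periodic coefficients at times $0,\Delta,\dots,n\Delta$. The drift vector and the diffusion matrix are both unknown, and reversibility is not assumed. We prove that the transition kernel at any single lag determines both coefficients. We then find the minimax rates for both coefficients as functions of $(n,\Delta)$, without logarithmic factors, and construct one estimator that attains them at high, intermediate and low frequency. In dimension $d\ge3$ the upper bound may exclude, for each diffusion, a discrete set of lags bounded away from zero.

## 1. The problem and previous results

Let
$$dX_t=b(X_t)\,dt+\sigma(X_t)\,dW_t\quad\text{in }\mathbb R^d,\qquad a=\tfrac12\sigma\sigma^\top ,$$
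where $\theta=(a,b)$ is $\mathbb Z^d$-periodic and $a$ is positive definite. The generator is $L=a_{ij}\partial_i\partial_j+b_i\partial_i$, with repeated indices summed, and $P_t=e^{tL}$. Let $\mu$ be the invariant density of the process on $\mathbb T=\mathbb R^d/\mathbb Z^d$, and let $X_0$ have density $\mu$ on $[0,1)^d$. We observe $X_0,X_\Delta,\dots,X_{n\Delta}\in\mathbb R^d$. For $d=1$ and known $\sigma$, this is the model of Abraham [1].

To my knowledge, the best previous results are the following.

* **High frequency** ($n\Delta\to\infty$, $n\Delta^2\to0$). For $d=1$ and smoothness $s$, the rates are $(n\Delta)^{-s/(2s+1)}$ for $b$ and $n^{-s/(2s+1)}$ for $a$ (Hoffmann [10]; Comte, Genon-Catalot and Rozenholc [6]). Abraham [1] obtains the drift rate, up to a logarithm, for Bayesian posteriors. Hoffmann and Ray [11] obtain the minimax rate in any dimension for generators $\nabla\cdot(f\nabla)$ with scalar $f$.
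* **Fixed $\Delta$, $d=1$.** Gobet, Hoffmann and Reiß [7] found the minimax rates for reflected diffusions. Nickl and Söhl [17] gave a Bayesian counterpart.
* **Fixed $\Delta$, $d\ge2$.** For the reversible reflected model $\nabla\cdot(f\nabla)$, Nickl [16] proved identification and consistency. Alberti, Barnes, Jambhale and Nickl [3] obtained the $L^1$ rate $n^{-(s-1)/(2s+2+d)}$ for $f$. The lower bounds in these papers concern $P_\Delta$, not the coefficient.
* **Identification.** Within reversible models, $L=\Delta^{-1}\log P_\Delta$ by the spectral theorem (Hansen and Scheinkman [9]). Without reversibility, each complex eigenvalue is known only modulo $2\pi i/\Delta$. This is the *aliasing problem*, and it does destroy identification for linear drifts (Phillips [18]).
* **Across regimes.** Chorowski [5] estimates a scalar volatility with one derivative optimally in the two extreme regimes. He leaves open the joint asymptotics in the lag and the time horizon.

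Abraham [1, §3.1] lists two open problems, both for $d=1$. One is to estimate $b$ and $\sigma$ simultaneously by a method that adapts to the sampling regime. The other is to find the minimax rates in the intermediate regime. We solve both, and treat general diffusions in any dimension.

## 2. Results

**Theorem 1 (no aliasing).** *Let $\Delta>0$.*

*(a) Let $(a,b)$ and $(\tilde a,\tilde b)$ be periodic, with $a,\tilde a\in C^2$ positive definite and $b,\tilde b\in C^1$. If their transition kernels on $\mathbb R^d$ agree at lag $\Delta$, then $a=\tilde a$ and $b=\tilde b$.*

*(b) Let $L,\tilde L$ be smooth elliptic diffusion generators on a closed connected manifold, with $e^{\Delta L}=e^{\Delta\tilde L}$. Then they have the same diffusion tensor $a$, and $\tilde L-L$ is a Killing field of the metric $a^{-1}$.*

The exception in (b) does occur. Modulo $\mathbb Z$, Brownian motions with drifts $0$ and $1/\Delta$ have the same kernel at lag $\Delta$.

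Write $\|\cdot\|_\tau$ for the norm of $H^\tau(\mathbb T)$, and $\|\cdot\|=\|\cdot\|_0$. Fix $s>5+d/2$, $R>1$ and $\bar\Delta<\infty$. Put
$$(s_a,q)=(s,1)\ \text{ if } d\ge2,\qquad (s_a,q)=(s+1,\tfrac12)\ \text{ if } d=1,$$
$$\Theta=\{(a,b):\ a\ge I/R,\ \|a-I\|_{s_a}\le R,\ \|b\|_s\le R\}.$$
The extra derivative of $a$ when $d=1$ is the convention of [7]. We give $\Theta$ the $L^2$ topology, in which it is compact. Define
$$\boxed{\ \rho_b=(n\Delta)^{-\frac{s}{2s+d}}+\Big(\frac{\Delta}{n}\Big)^{\frac{s}{2s+d+4}},\qquad \rho_a=n^{-\frac{s_a}{2s_a+d}}+\Big(\frac{\Delta^{2q}}{n}\Big)^{\frac{s_a}{2s_a+d+4q}}.\ }$$
We allow all lags in
$$\mathcal D_n=\{\Delta\le\bar\Delta:\ n\Delta\ge n^{(2d-2)/(2s+d)}(\log n)^3\}.$$
The lower bound on $n\Delta$ makes the path explore the period cell. For $d=1$ it reads $n\Delta\ge(\log n)^3$.

An estimator *attains the rates on* $\mathcal K\subset\Theta\times(0,\bar\Delta]$ if
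$$\lim_{C\to\infty}\limsup_{n\to\infty}\ \sup_{(\theta,\Delta)\in\mathcal K,\ \Delta\in\mathcal D_n}\mathbb P_\theta\big(\|\hat a-a\|>C\rho_a\ \text{ or }\ \|\hat b-b\|>C\rho_b\big)=0 .$$

For a periodic perturbation $\eta=(\alpha,\beta)$ of $(a,b)$, let $D=\alpha_{ij}\partial_i\partial_j+\beta_i\partial_i$. Call $(\theta,\Delta)$ *regular* if the derivative of $\theta\mapsto P_\Delta$ is injective. Precisely, $\eta=0$ must be the only $C^2$ perturbation such that
$$\int_0^\Delta P_{\Delta-t}DP_tf\,dt=0\quad\text{for all } f(x)=e^{\xi\cdot x},\ \xi\in\mathbb R^d. \tag{1}$$

**Theorem 2 (minimax rates).**

*(a) For every neighbourhood $\Theta_0$ of $(I,0)$ in $\Theta$ there is $c>0$ such that*
$$\liminf_{n\to\infty}\ \inf_{\Delta\in\mathcal D_n}\ \inf_{\hat b}\ \sup_{\theta\in\Theta_0}\mathbb P_\theta(\|\hat b-b\|>c\rho_b)\ge\tfrac12 .$$
*The same holds for $a$ with $\rho_a$. If $d\ge2$, the bound for $b$ holds even when $a=I$ is known.*

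*(b) The estimator of Section 7 attains the rates on*

1. *all of $\Theta\times(0,\bar\Delta]$, if $d\le2$;*
2. *$\Theta\times(0,\Delta_0]$ in every dimension, for a constant $\Delta_0=\Delta_0(d,s,R)>0$;*
3. *every compact set of regular pairs, in every dimension.*

*(c) Let $\Theta_{\rm iso}\subset\Theta$ be the submodel in which $a(x)$ is a scalar multiple of $I$ for each $x$. The estimator restricted to $\Theta_{\rm iso}$ attains the rates on $\Theta_{\rm iso}\times(0,\bar\Delta]$ in every dimension. In particular, $\rho_b$ is the minimax drift rate there.*

**Proposition 3.** *The regular pairs form an open subset of $\Theta\times(0,\bar\Delta]$. For each $\theta$, all but finitely many $\Delta\in(0,\bar\Delta]$ are regular. Every $\Delta$ is regular if $d\le2$, or if the diffusion on $\mathbb T$ is reversible.*

The formulas for the rates have the following consequences.

* The continuous-observation drift rate $(n\Delta)^{-s/(2s+d)}$ is achievable exactly when $n\Delta^{s+1+d/2}=O(1)$. This is far weaker than the customary condition $n\Delta^2\to0$. The corresponding threshold for $a$ is $n\Delta^{s_a+d/2}=O(1)$.
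* At fixed $\Delta$ and $d\ge2$, both rates equal $n^{-s/(2s+d+4)}$. For $d=1$ we recover the exponents of [7].
* For given $n$, the best lag for the drift is $\Delta\asymp n^{-2/(2s+d+2)}$. It yields the rate $n^{-s/(2s+d+2)}$.

**What is not proved.** I do not know whether non-regular pairs exist when $d\ge3$. The estimator uses $s$ and $R$. It is a minimum-distance estimator, and I make no claim about Bayesian posteriors or computational cost.

## 3. Proof of Theorem 1

We use two classical facts about $L$ on $\mathbb T$, or on a closed manifold with a smooth reference measure. Let $V_\Lambda$ be the sum of the complex generalized eigenspaces of $L$ with $\operatorname{Re}\lambda\ge-\Lambda$.

**(F1) Completeness and Weyl's law** (Carleman, Keldysh; see [2, §§14–16] and [8, Ch. V, §§10–11]). The spaces $V_\Lambda$ are finite-dimensional, their union is dense in $L^2$, and
$$\dim V_\Lambda\sim c_d\operatorname{vol}(a)\Lambda^{d/2},\qquad \operatorname{vol}(a):=\int(\det a)^{-1/2}.$$
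The spectrum lies inside a parabola around the negative axis, so it does not matter whether eigenvalues are counted by modulus or by real part.

**(F2) Unique continuation** [13, Theorem 17.2.6]. A solution of $Lu=\lambda u$ on a connected domain that vanishes on a nonempty open set vanishes identically.

By spectral mapping, $V_\Lambda$ is also the sum of the generalized eigenspaces of the compact operator $P_\Delta$ for eigenvalues of modulus at least $e^{-\Delta\Lambda}$. Hence $V_\Lambda$ is the same for $L$ and $\tilde L$, and is invariant under both.

**Step 1: the diffusion matrix.** By (F1), $\operatorname{vol}(a)=\operatorname{vol}(\tilde a)$. Let $f_1,\dots,f_N$ be an orthonormal basis of $V_\Lambda$. The real part of the trace is unaffected by aliasing:
$$-\operatorname{Re}\operatorname{tr}(L|_{V_\Lambda})=-\Delta^{-1}\log\big|\det(P_\Delta|_{V_\Lambda})\big|=-\operatorname{Re}\operatorname{tr}(\tilde L|_{V_\Lambda}).$$
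By (F1), this quantity is asymptotic to $\frac d{d+2}N\Lambda$ as $\Lambda\to\infty$.

Integration by parts gives $-\operatorname{Re}\langle Lf,f\rangle=\int a\nabla f\cdot\nabla\bar f+O(\|f\|^2)$, and likewise for $\tilde L$. Put $a_*=(a+\tilde a)/2$. Averaging the two traces gives
$$\sum_{k\le N}\int a_*\nabla f_k\cdot\nabla\bar f_k\sim\frac d{d+2}N\Lambda .$$
By the variational principle, the left side is at least the sum of the $N$ lowest eigenvalues of the self-adjoint operator $-\nabla\cdot(a_*\nabla)$. By Weyl's law, that sum is asymptotic to
$$\frac d{d+2}N\Lambda\,\Big(\frac{\operatorname{vol}(a)}{\operatorname{vol}(a_*)}\Big)^{2/d}.$$
Therefore $\operatorname{vol}(a_*)\ge\operatorname{vol}(a)=\frac12(\operatorname{vol}(a)+\operatorname{vol}(\tilde a))$. The function $A\mapsto(\det A)^{-1/2}$ is strictly convex on positive definite matrices, so $a=\tilde a$.

Thus $\tilde L-L=\beta\cdot\nabla$ is a vector field. It preserves each $V_\Lambda$ and commutes with $P_\Delta$ there.

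**Step 2: part (b).** Let $\Phi_t$ be the flow of $\beta$. On $V_\Lambda$, the map $f\mapsto f\circ\Phi_t$ is the exponential of $t\beta\cdot\nabla$, by uniqueness for the transport equation. So it commutes with $P_\Delta$ on $V_\Lambda$, and by density on $L^2$. The generator obtained by transporting $L$ with $\Phi_t$ therefore has the same $P_\Delta$ as $L$. By Step 1, $\Phi_t$ preserves $a$. This proves (b).

**Step 3: part (a).** We first prove a lemma that is used again in Section 6.

**Lemma 4.** *Let $\beta$ be a periodic $C^1$ vector field such that $\beta\cdot\nabla$ preserves every $V_\Lambda$. Suppose $\beta\cdot\nabla\chi=0$ for a map $\chi(x)=x+\phi(x)$ with $\phi$ periodic and $C^2$. Then $\beta=0$.*

*Proof.* The map $\chi$ has degree one on $\mathbb T$, so $\int_{\mathbb T}\det\nabla\chi=1$. Hence $\nabla\chi$ is invertible on a nonempty open set $O$, and $\beta=0$ on $O$.

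The space $\{g\in V_\Lambda:g|_O=0\}$ is finite-dimensional and $L$-invariant. By (F2) it contains no eigenfunction, so it is zero. It contains $\beta\cdot\nabla f$ for every $f\in V_\Lambda$. Thus the bounded operator $\beta\cdot\nabla:L^2\to H^{-1}$ vanishes on a dense set. ∎

We apply the lemma to the harmonic coordinates of periodic homogenization. Let $v=\int b\mu$. By the Fredholm alternative and Schauder theory, $L\phi=v-b$ has a periodic $C^2$ solution. Then $\chi=x+\phi$ satisfies $L\chi=v$, so $P_\Delta\chi=\chi+\Delta v$. Construct $\tilde\chi,\tilde v$ in the same way for $\tilde L$.

The periodic function $g=\chi-\tilde\chi$ satisfies $P_\Delta g-g=\Delta(v-\tilde v)$. Integrating against $\mu$ gives $v=\tilde v$. Positivity of the kernel then shows that $g$ is constant. Hence $(\tilde L-L)\chi=0$, and Lemma 4 gives $\beta=0$. ∎

## 4. Conditional moments

From now on, constants in $\lesssim$ depend only on $d,s,R,\bar\Delta$ unless stated otherwise. Let $e_k=e^{2\pi ik\cdot x}$, and let $\Pi_K$ be the projection on frequencies $|k|_\infty\le K$. The norms adapted to the lag are
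$$\|f\|_{\tau,\Delta}^2=\sum_k(1+4\pi^2\Delta|k|^2)^\tau|f_k|^2 .$$
Multiplication by a $C^2$ function is bounded in these norms for $\tau=0,\pm1,\pm2$, uniformly in $\Delta\le\bar\Delta$, by Leibniz' rule and duality. Multiplication by an element of $H^r$, $r>d/2$, is bounded on $H^\tau$ for $|\tau|\le r$. Splitting at frequency $K$ gives, for $p,r\ge0$,
$$\|f\|\lesssim(1+\Delta K^2)^p\|f\|_{-2p,\Delta}+K^{-r}\|f\|_r. \tag{2}$$

### Parabolic estimates

For $\xi\in\mathbb C^d$, define operators on periodic functions by
$$L_\xi=e^{-\xi\cdot x}Le^{\xi\cdot x}=L+\xi_jB_j+a_{jk}\xi_j\xi_k,\qquad B_j=2a_{jk}\partial_k+b_j .$$
Define $D_\xi$ in the same way. Put $S^\xi_t=\int_0^te^{rL_\xi}dr$ and $S_t=S_t^0$.

For $1-s\le\tau\le s$, the operator $L_\xi$ generates an analytic semigroup on $H^\tau$ with domain $H^{\tau+2}$, and the semigroup is entire in $\xi$. Uniformly on $\Theta$, and for bounded $t$ and $\xi$,
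$$\|e^{tL_\xi}f\|_{\tau'}\lesssim t^{-(\tau'-\tau)/2}\|f\|_\tau\quad(\tau\le\tau'\le s+2),\qquad \|S_t^\xi f\|_{\tau+j}\lesssim t^{1-j/2}\|f\|_\tau\quad(j=0,1,2). \tag{3}$$

These are standard estimates, but we check the range of $\tau$. Let $\mathcal J$ be the Fourier multiplier $\langle k\rangle=(1+|k|^2)^{1/2}$. The Fourier matrix of $[\mathcal J^\tau,a]\mathcal J^{1-\tau}$ is bounded by a multiple of
$$|a_{k-l}|\big(\langle k-l\rangle+\langle k-l\rangle^s\min(\langle k\rangle,\langle l\rangle)^{1-s}\big).$$
This is a summable convolution kernel plus a Hilbert–Schmidt kernel, so the commutator has order $\tau-1$. Hence Gårding's inequality holds in the form
$$-\operatorname{Re}\langle L_\xi f,f\rangle_{H^{\tau+1}}\ge c\|f\|^2_{\tau+2}-C\|f\|_{\tau+1}^2 .$$
The generation theorem for coercive forms [19, §3.6], applied to $H^{\tau+2}\subset H^{\tau+1}\subset H^\tau$, gives the semigroup. Interpolation, iteration and the identity $L_\xi S_t^\xi=e^{tL_\xi}-1$ give (3).

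We record some consequences.

* Splitting at frequency $\Delta^{-1/2}$ gives
$$\|S_tf\|\lesssim\Delta\|f\|_{-2,\Delta}\qquad(t\le\Delta). \tag{4}$$
* Integration by parts in time gives
$$\int_0^te^{(t-r)L_\xi}F(r)\,dr=S^\xi_tF(0)+\int_0^tS^\xi_{t-r}\,\partial_rF(r)\,dr. \tag{5}$$
* $P_\Delta H^s$ is dense in $H^s$. Indeed, a functional that annihilates it annihilates $P_tf$ for $t\ge\Delta$. By analyticity it does so for all $t>0$, and hence it annihilates $f$.
* The time-one transition density on $\mathbb T$ is bounded above and below, uniformly on $\Theta$ [4]. Hence $\mu\asymp1$ and $\|P_tf-\int f\mu\|_\infty\lesssim e^{-ct}\|f\|_\infty$.
* Since $\int f\mu=\int(P_1f)\mu$, estimate (3) gives $\|\mu\|_{s-1}\lesssim1$. If $d=1$, then $(a\mu)'-b\mu$ is constant, and bootstrapping gives $\|\mu\|_{s+1}\lesssim1$.

### The regression functions

Let
$$U(t,\xi)(x)=\mathbb E_xe^{\xi\cdot(X_t-x)}=(e^{tL_\xi}1)(x)=1+\xi_ju_j(t,x)+\xi_j\xi_ku_{jk}(t,x)+\cdots,$$
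with $u_{jk}$ symmetric. The functions $u_j,u_{jk}$ vanish at $t=0$ and solve
$$\partial_tu_j=Lu_j+b_j,\qquad \partial_tu_{jk}=Lu_{jk}+a_{jk}+\tfrac12(B_ju_k+B_ku_j). \tag{6}$$
We have $U-1=S^\xi_t(L_\xi1)$ and $\|L_\xi1\|_s\lesssim1$. By (3) and Cauchy's formula in $\xi$, each $u\in\{U-1,u_j,u_{jk}\}$ satisfies
$$\|u(t)\|_{s+i}\lesssim t^{1-i/2},\qquad\|\partial_tu(t)\|_{s+i}\lesssim t^{-i/2}\qquad(i=0,1,2). \tag{7}$$

Let $\mathbb B$ be the unit ball of $\mathbb R^d$. Define the periodic functions
$$M_1=\Delta^{-1}(u_j(\Delta))_j,\qquad M_2=\Delta^{-1}(u_{jk}(\Delta))_{jk},\qquad M_3=(U(\Delta,\xi))_{\xi\in\mathbb B}.$$
The last takes values in $L^2(\mathbb B)$, and its norms are understood accordingly. If $d=1$, let $M_4=\Delta^{1/2}(1-\Delta\partial_x^2)^{-1}\mu'$. If $d\ge2$, let $M_4=0$.

**Lemma 5.** *For $K\ge1$ and $l=2,3,4$,*
$$\|M_1-\Pi_KM_1\|\lesssim K^{-s}(1+\Delta K^2)^{-1},\qquad\|M_l-\Pi_KM_l\|\lesssim K^{-s_a}(1+\Delta K^2)^{-q}.$$

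*Proof.* By (7), $\|M_l\|_s+\Delta\|M_l\|_{s+2}\lesssim1$ for $l=1,2$, and $\|M_3\|_{s+2}\lesssim1$. This leaves only $d=1$ and $l=2,4$. There it suffices to show that
$$\|M_l\|_{s+1}+\Delta^{1/2}\|M_l\|_{s+2}\lesssim1 .$$
For $l=4$ this follows from $\|\mu\|_{s+1}\lesssim1$.

For $l=2$, write (6) as $\partial_tu_{11}=au_{11}''+a+F$, with $F=2au_1'+bu_1+bu_{11}'$. Then $F(0)=0$, and $\|\partial_tF\|_s\lesssim t^{-1/2}$ by (7). Let $S^\circ_t$ be the integrated semigroup of $a\partial_x^2$. It satisfies (3) with $s+1$ in place of $s$. By (5),
$$u_{11}(\Delta)=S^\circ_\Delta a+\int_0^\Delta S^\circ_{\Delta-t}\,\partial_tF\,dt .$$
Hence $\|u_{11}(\Delta)\|_{s+1}\lesssim\Delta$ and $\|u_{11}(\Delta)\|_{s+2}\lesssim\Delta^{1/2}$. ∎

## 5. Stability

Tildes refer to a second parameter $\tilde\theta\in\Theta$. In the propositions of this section,
$$\eta=(\alpha,\beta)=\tilde\theta-\theta,\qquad \delta_l=\|\tilde M_l-M_l\|.$$

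### Lags below a constant

**Proposition 6.** *There is $\Delta_0>0$ such that, for $\Delta\le\Delta_0$ and all $\theta,\tilde\theta\in\Theta$,*
$$\|\beta\|_{-2,\Delta}\lesssim\delta_1+\delta_2,\qquad\|\alpha\|_{-2,\Delta}\lesssim\Delta^{1/2}\delta_1+\delta_2 .$$

There is no additive discretization error in these bounds. This is why no condition like $n\Delta^2\to0$ is needed.

*Proof.* We first reverse (4): for small $\Delta$,
$$\|S_\Delta f\|\gtrsim\Delta\|f\|_{-2,\Delta}. \tag{8}$$
Let $A=\nabla\cdot(a\nabla)$ and $v(t)=\int_0^te^{rA}f\,dr$. By the spectral theorem, $\|v(t)\|$ is nondecreasing. Since $(1-e^{-z})/z\ge1/(1+z)$ for $z\ge0$,
$$\|v(\Delta)\|\ge\Delta\|(1-\Delta A)^{-1}f\|\gtrsim\Delta\|f\|_{-2,\Delta}.$$
The last step is dual to $\|(1-\Delta A)g\|\lesssim\|g\|_{2,\Delta}$. The operator $L-A$ has order one, so (3) gives
$$\|S_\Delta f-v(\Delta)\|=\Big\|\int_0^\Delta P_{\Delta-t}(L-A)v(t)\,dt\Big\|\lesssim\Delta^{1/2}\|v(\Delta)\|.$$
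This proves (8).

Put $e=\|\eta\|_{-2,\Delta}$ and $w_j=\tilde u_j-u_j$. By (6), $\partial_tw_j=\tilde Lw_j+\beta_j+Du_j$. The source $Du_j$ vanishes at $t=0$. Also $\|D\partial_tu_j\|_{-2,\Delta}\lesssim e$, because $\partial_tu_j$ is bounded in $H^s\subset C^4$. By (4) and (5), for $t\le\Delta$,
$$\|w_j(t)-\tilde S_t\beta_j\|\lesssim\Delta^2e,\qquad\|w_j(t)\|\lesssim\Delta e .$$

Similarly, $w_{jk}=\tilde u_{jk}-u_{jk}$ solves $\partial_tw_{jk}=\tilde Lw_{jk}+\alpha_{jk}+F+G$, where
$$F=Du_{jk}+\tfrac12\big((\tilde B_j-B_j)u_k+(\tilde B_k-B_k)u_j\big),\qquad G=\tfrac12(\tilde B_jw_k+\tilde B_kw_j).$$
The source $F$ contributes $O(\Delta^2e)$ in $L^2$, exactly as before. Since $\|G\|_{-1}\lesssim\Delta e$, the source $G$ contributes $O(\Delta^{3/2}e)$ by (3). Applying (8) to $\tilde S_\Delta$ gives
$$\|\beta\|_{-2,\Delta}\lesssim\delta_1+\Delta e,\qquad\|\alpha\|_{-2,\Delta}\lesssim\delta_2+\Delta^{1/2}e .$$
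For small $\Delta$, adding these and absorbing gives $e\lesssim\delta_1+\delta_2$. Substituting back finishes the proof. ∎

### Lags bounded away from zero

Fix $\Delta_1>0$ and let $\Delta\in[\Delta_1,\bar\Delta]$. In this subsection constants may depend on $\Delta_1$. For an arbitrary perturbation $\eta$ and $\xi\in\mathbb B$, define $T=T_{\tilde\theta,\theta,\Delta}$ by
$$T\eta(\xi)=\int_0^\Delta e^{(\Delta-t)\tilde L_\xi}D_\xi U(t,\xi)\,dt .$$
Duhamel's formula gives the pseudo-linearization identity (compare [16])
$$\tilde M_3-M_3=T(\tilde\theta-\theta). \tag{9}$$
By analyticity in $\xi$, condition (1) is equivalent to $T_{\theta,\theta,\Delta}\,\eta=0$.

Regard $\eta(x)$ as a vector in the Euclidean space $E=\mathrm{Sym}_d\times\mathbb R^d$. Then $D_\xi U=\eta\cdot J$, where
$$J(t,\xi)=\Big(\big((\partial_i+\xi_i)(\partial_j+\xi_j)U\big)_{ij},\ \big((\partial_i+\xi_i)U\big)_i\Big).$$
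By (7), $J$ and $\partial_tJ$ are bounded in $H^{s-2}$. Duhamel's formula shows that $e^{tL_\xi}:H^2\to L^2$ is norm-continuous in $(\theta,t,\xi)$. Interpolating with (7), $J$ is continuous in $(\theta,t,\xi)$ with values in $H^{s-2}$.

**Lemma 7.** *Let $-3\le\tau\le s-3$. If $\eta\in H^\tau$ and $T\eta\in H^{\tau+3}$, then $\eta\in H^{\tau+1}$ and*
$$\|\eta\|_{\tau+1}\lesssim\|T\eta\|_{\tau+3}+\|\eta\|_\tau .$$

*Proof.* Apply $\tilde L_\xi$ to (5) with $F=\eta\cdot J$. This gives
$$\eta\cdot J(\Delta,\xi)=-\tilde L_\xi T\eta(\xi)+e^{\Delta\tilde L_\xi}\big(\eta\cdot J(0,\xi)\big)+\int_0^\Delta e^{(\Delta-t)\tilde L_\xi}\big(\eta\cdot\partial_tJ\big)\,dt .$$
By (3), the last two terms are $O(\|\eta\|_\tau)$ in $H^{\tau+1}$.

We claim that the matrix $\mathcal G(x)=\int_{\mathbb B}(JJ^\top)(\Delta,\xi)(x)\,d\xi$ is positive definite on $E$. Suppose $\eta_0\in E$ is a null vector at $x_0$. Then $\eta_0\cdot J(\Delta,\xi)(x_0)=0$ for $\xi\in\mathbb B$, and hence for all $\xi\in\mathbb C^d$. Take $\xi=2\pi ik$. The functional $f\mapsto\eta_0\cdot(\nabla^2f,\nabla f)(x_0)$ then vanishes on every $P_\Delta e_k$. These functions span a dense subspace of $H^s$, so $\eta_0=0$.

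By compactness, $\mathcal G\ge cI$ uniformly in $(\theta,\Delta,x)$. Hence $\mathcal G^{-1}$ is bounded in $H^{s-2}$. The identity
$$\eta=\mathcal G^{-1}\int_{\mathbb B}J(\Delta,\xi)\,\big(\eta\cdot J(\Delta,\xi)\big)\,d\xi$$
now proves the lemma. ∎

**Lemma 8.** *Let $\theta_m,\tilde\theta_m\to\theta$ and $\Delta_m\to\Delta>0$, and put $T_m=T_{\tilde\theta_m,\theta_m,\Delta_m}$. Suppose $\|\eta_m\|_{-2}=1$ and $\|T_m\eta_m\|\to0$. Then a subsequence of $\eta_m$ converges in $H^{-3}$ to a nonzero $\eta\in C^2$ satisfying (1).*

*Proof.* By Rellich's theorem, a subsequence converges in $H^{-3}$ to some $\eta$. Lemma 7 with $\tau=-3$ shows that $\eta\ne0$.

The operators $T_m$ are uniformly bounded from $H^{-3}$ to $H^{-3}$. By the continuity noted above, they converge to $T_{\theta,\theta,\Delta}$ on smooth perturbations. Hence $T_{\theta,\theta,\Delta}\,\eta=0$. Repeated use of Lemma 7 gives $\eta\in H^{s-2}\subset C^2$. ∎

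**Proposition 9.** *Let $\mathcal K$ be a compact set of regular pairs. Then $\|\tilde\theta-\theta\|_{-2}\le C_{\mathcal K}\,\delta_3$ for all $(\theta,\Delta)\in\mathcal K$ and all $\tilde\theta\in\Theta$.*

*Proof.* Otherwise there are $(\theta_m,\Delta_m)\to(\theta,\Delta)\in\mathcal K$ and $\tilde\theta_m\to\tilde\theta$ along which $\delta_3/\|\tilde\theta_m-\theta_m\|_{-2}\to0$. In the limit, $\tilde M_3=M_3$. Moment generating functions on $\mathbb B$ determine the transition kernels, so $\tilde\theta=\theta$ by Theorem 1.

By (9), Lemma 8 applies to $\eta_m=(\tilde\theta_m-\theta_m)/\|\tilde\theta_m-\theta_m\|_{-2}$. Its conclusion contradicts regularity. ∎

### A gain in dimension one

As in [7], the invariant density improves the recovery of $a$.

**Proposition 10.** *If $d=1$, then for all $\Delta\le\bar\Delta$,*
$$\|\alpha\|_{-1,\Delta}\lesssim\|\alpha\|_{-2,\Delta}+\Delta^{1/2}\|\beta\|_{-2,\Delta}+\delta_4 .$$

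*Proof.* Let $\nu=\tilde\mu-\mu$. Subtracting the two stationary equations gives $(\alpha\mu)''=(\beta\mu+\tilde b\nu-(\tilde a\nu)')'$. Therefore
$$\|\alpha\mu\|_{-1,\Delta}=\|(1-\Delta\partial_x^2)(\alpha\mu)\|_{-3,\Delta}\le\|\alpha\mu\|_{-2,\Delta}+\Delta^{1/2}\|\beta\mu+\tilde b\nu-(\tilde a\nu)'\|_{-2,\Delta}.$$
Since $\int\nu=0$, we have $\|\nu\|_{-2,\Delta}\le\|\nu'\|_{-2,\Delta}=\Delta^{-1/2}\delta_4$. The claim follows because $\mu$, $1/\mu$, $\tilde a$, $\tilde a'$ and $\tilde b$ are bounded in $C^2$. ∎

## 6. Proof of Proposition 3

By Lemma 8, a limit of non-regular pairs is non-regular. So the regular set is open.

Now let $\eta\in C^2$ satisfy (1), and put
$$Q_\xi=\int_0^\Delta e^{(\Delta-t)L_\xi}D_\xi e^{tL_\xi}\,dt .$$
Then $Q_\xi1=0$ for all complex $\xi$. Since $Q_\xi e_k=e_kQ_{\xi+2\pi ik}1$, we get $Q_\xi=0$ on $H^2$. Differentiating the integrand in $t$ shows that, on $H^4$,
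$$D_\xi e^{\Delta L_\xi}-e^{\Delta L_\xi}D_\xi=Q_\xi L_\xi-L_\xi Q_\xi=0. \tag{10}$$
In particular, $D$ preserves every $V_\Lambda$.

**All but finitely many lags.** The operator $P_1:L^2\to H^s$ has dense range and preserves $\bigcup_\Lambda V_\Lambda$. So this union is dense in $H^s\subset C^2$. By compactness of $\mathbb T$, there is $\Lambda=\Lambda(\theta)$ such that the vectors $(\nabla^2f,\nabla f)(x)$, $f\in V_\Lambda$, span $E\otimes\mathbb C$ at every $x$. (This use of finitely many eigenfunctions follows [3], where it is applied to gradients.) Thus $D|_{V_\Lambda}=0$ implies $\eta=0$.

The linear map $Y\mapsto\int_0^\Delta e^{(\Delta-t)L}Ye^{tL}dt$ on $\operatorname{End}(V_\Lambda)$ annihilates $D|_{V_\Lambda}$. Its eigenvalues are $\int_0^\Delta e^{(\Delta-t)\lambda+t\lambda'}dt$, where $\lambda,\lambda'$ run through the finite spectrum of $L|_{V_\Lambda}$. Such an integral vanishes only if $\Delta(\lambda-\lambda')\in2\pi i\mathbb Z\setminus\{0\}$. This excludes finitely many $\Delta\le\bar\Delta$. It excludes none if the spectrum is real, as it is for reversible diffusions.

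**Positive solutions.** For real $\xi$, the Krein–Rutman theorem gives a simple principal eigenvalue $e^{\Delta\lambda(\xi)}$ of $e^{\Delta L_\xi}$. Its eigenfunction $\phi_\xi>0$ satisfies $L_\xi\phi_\xi=\lambda(\xi)\phi_\xi$. Normalize it by $\int\phi_\xi=1$. By perturbation theory for simple eigenvalues, $\lambda(\xi)$ and $\phi_\xi\in H^s$ are smooth in $\xi$, with $\lambda(0)=0$ and $\phi_0=1$.

By (10), $D_\xi\phi_\xi=c\,\phi_\xi$ for some constant $c$. Then $0=Q_\xi\phi_\xi=c\Delta e^{\Delta\lambda(\xi)}\phi_\xi$, so $c=0$. The positive functions $\psi_\xi=e^{\xi\cdot x}\phi_\xi$ therefore satisfy
$$L\psi_\xi=\lambda(\xi)\psi_\xi,\qquad D\psi_\xi=0. \tag{11}$$
Put $w=\log\psi_\xi$, so that $\lambda(\xi)=Lw+a\nabla w\cdot\nabla w$. Integrating against $\mu$ gives
$$\lambda(\xi)=\xi\cdot\int b\mu+\int(a\nabla w\cdot\nabla w)\mu .$$
Also $\int_{\mathbb T}\nabla w=\xi$. Hence, for large $|\xi|$,
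$$\lambda(\xi)\gtrsim\|\nabla w\|^2\ge|\xi|^2. \tag{12}$$

**Claim.** *In any dimension, if $\alpha=\omega a$ for a scalar function $\omega$, then $\eta=0$.*

Indeed, (11) gives $\lambda(\xi)\,\omega=-(\beta-\omega b)\cdot\nabla w$. By (12), $\|\omega\|=O(\lambda(\xi)^{-1/2})$, which tends to $0$ as $|\xi|\to\infty$. So $D=\beta\cdot\nabla$. Differentiating $D\psi_\xi=0$ at $\xi=0$ shows that $D$ annihilates a map of the form $x+(\text{periodic})$. Lemma 4 gives $\beta=0$.

**Dimension at most two.** The claim settles $d=1$. Let $d=2$, and suppose that $\alpha(x_0)$ is not a multiple of $a(x_0)$. The binary quadratic forms $a(x_0)$ and $\alpha(x_0)$ then have no common complex root, since the roots of $a(x_0)$ are non-real and conjugate. Their resultant is therefore nonzero on a disc around $x_0$.

Consider $C^3$ solutions of the system $Lu=u$, $Du=0$ on this disc. Differentiating each equation once gives four linear equations for the four third derivatives of $u$. Their determinant is the resultant. So the third derivatives are linear functions of the 2-jet of $u$, with continuous coefficients. By uniqueness for ordinary differential equations along rays, $u$ is determined by its 2-jet at $x_0$. The solution space thus has dimension at most six.

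On the other hand, by (12) the level set $\{\lambda(\xi)=1\}$ meets every ray from the origin, so it is infinite. The corresponding functions $\psi_\xi$ solve the system. They are linearly independent on $\mathbb R^2$, since they transform by distinct characters of $\mathbb Z^2$. By (F2) they are independent on the disc. This is a contradiction. Hence $\alpha$ is everywhere a multiple of $a$, and the claim applies. ∎

## 7. The estimator and the upper bounds

Define $K_a,K_b>0$ by
$$K_a^{2s_a+d}(1+\Delta K_a^2)^{2q}=n,\qquad K_b^{2s+d}(1+\Delta K_b^2)^2=n\Delta .$$
Then $K_a^{-s_a}\asymp\rho_a$ and $K_b^{-s}\asymp\rho_b$. Both $K_a$ and $K_b$ tend to infinity uniformly on $\mathcal D_n$. Also $K_b\lesssim K_a\le n^{1/(2s+d)}$; for $d=1$, use $(1+\Delta K^2)/\Delta\ge K^2$. Put
$$\epsilon_a=\Big(\frac{K_a^d}{n}\Big)^{1/2}=\frac{K_a^{-s_a}}{(1+\Delta K_a^2)^{q}},\qquad\epsilon_b=\Big(\frac{K_b^d}{n\Delta}\Big)^{1/2}=\frac{K_b^{-s}}{1+\Delta K_b^2}.$$
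Comparing the first expressions, and then the second, gives
$$\Delta^{1/2}\epsilon_b\lesssim\epsilon_a\lesssim\epsilon_b. \tag{13}$$

**Construction.** Let $Z_i=X_{(i+1)\Delta}-X_{i\Delta}$ for $0\le i<n$. The responses
$$Z_i/\Delta,\qquad Z_iZ_i^\top/(2\Delta),\qquad(e^{\xi\cdot Z_i})_{\xi\in\mathbb B}$$
have conditional means $M_1,M_2,M_3$ evaluated at $X_{i\Delta}$. Let $\hat M_1,\hat M_2,\hat M_3$ be their least squares fits by trigonometric polynomials in $X_{i\Delta}$, of degrees at most $K_b,K_a,K_a$ respectively.

Let $\hat\mu_k=n^{-1}\sum_{i<n}\bar e_k(X_{i\Delta})$. If $d=1$, define $\hat M_4$ by replacing $\mu$ with $\sum_{|k|\le K_a}\hat\mu_ke_k$ in the definition of $M_4$. Otherwise put $\hat M_4=0$.

The estimator $\hat\theta$ is a measurable minimizer over the compact set $\Theta$ of the continuous function
$$\Gamma(\vartheta)=\epsilon_b^{-1}\|\hat M_1-M_1^\vartheta\|+\epsilon_a^{-1}\sum_{l=2}^4\|\hat M_l-M_l^\vartheta\| .$$
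The same formula is used for all $(n,\Delta)$. The regression step is as in [6]. Fitting exact finite-lag moments was proposed as a numerical method by Honisch and Friedrich [12], building on Lade [14].

**The design.** For all $t>0$,
$$\Big\|P_tf-\int f\mu\Big\|_{H^2}\lesssim t^{-2}\|f\|_{H^{-2}} .$$
For $t\le2$ this follows from (3). For $t>2$, write $P_t=P_1P_{t-2}P_1$ and use exponential mixing.

For $k\ne0$ we have $\|\mu\bar e_k\|_{-2}\lesssim|k|^{-2}$. So the covariance of $e_k(X_0)$ and $e_k(X_t)$ is $O(\min\{1,(t|k|^2)^{-2}\})$. Summing over lags gives
$$\mathbb E|\hat\mu_k-\mu_k|^2\lesssim\frac1n\Big(1+\frac1{\Delta|k|^2}\Big). \tag{14}$$
With $K_*=\max(K_a,K_b)$, it follows that
$$\mathbb E\sum_{|k|_\infty\le2K_*}|\hat\mu_k-\mu_k|\lesssim\frac{K_*^d}{\sqrt n}+\frac{K_*^{d-1}\log n}{\sqrt{n\Delta}},$$
which tends to $0$ uniformly on $\Theta\times\mathcal D_n$.

Let $\Omega$ be the event that this sum is at most $\frac12\inf\mu$, so that $\mathbb P(\Omega)\to1$ uniformly. Write $\|f\|_{\rm emp}^2=n^{-1}\sum_{i<n}|f(X_{i\Delta})|^2$. On $\Omega$, Young's inequality for Fourier coefficients gives $\|f\|_{\rm emp}^2\ge\frac12(\inf\mu)\|f\|^2$ for all trigonometric polynomials of degree at most $K_*$.

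**The regressions.** Consider one of the three fits, with degree $K$, mean function $M$ and errors $\varepsilon_i$. Put $g=\hat M-\Pi_KM$. The normal equations give
$$\|g\|_{\rm emp}^2\le\|g\|\Big(\sum_{|k|_\infty\le K}\Big|\frac1n\sum_{i<n}\bar e_k(X_{i\Delta})\varepsilon_i\Big|^2\Big)^{1/2}+\|g\|_{\rm emp}\|M-\Pi_KM\|_{\rm emp}.$$
The $\varepsilon_i$ are martingale differences. By orthogonality and stationarity on $\mathbb T$,
$$\mathbb E\big[\|\hat M-M\|^2\mathbf 1_\Omega\big]\lesssim\frac{K^d}{n}\,\mathbb E|\varepsilon_0|^2+\|M-\Pi_KM\|^2 .$$
Since $a$ and $b$ are bounded, $\mathbb E|\varepsilon_0|^2$ is $O(1/\Delta)$ for the first response and $O(1)$ for the other two. For $d=1$, (14) gives $\mathbb E\|\hat M_4-\Pi_{K_a}M_4\|^2\lesssim K_a/n$. Together with Lemma 5, these bounds show that
$$\mathbb E_\theta[\Gamma(\theta)\mathbf 1_\Omega]\lesssim1. \tag{15}$$

**Proof of Theorem 2(b) and (c).** Take $\tilde\theta=\hat\theta$ in Section 5. Since $\Gamma(\hat\theta)\le\Gamma(\theta)$, we have $\delta_1\le2\epsilon_b\Gamma(\theta)$ and $\delta_l\le2\epsilon_a\Gamma(\theta)$ for $l\ge2$.

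Apply Proposition 6 if $\Delta\le\Delta_0$, and Proposition 9 on a compact set of regular pairs. In the second case $\Delta$ is bounded below, and constants may depend on the set. In both cases (13) gives
$$\|\hat b-b\|_{-2,\Delta}\lesssim\epsilon_b\Gamma(\theta),\qquad\|\hat a-a\|_{-2,\Delta}\lesssim\epsilon_a\Gamma(\theta).$$
If $d=1$, Proposition 10 and (13) improve the second bound to the norm $\|\cdot\|_{-1,\Delta}$. So in every dimension it holds in the norm $\|\cdot\|_{-2q,\Delta}$. Now (2) gives
$$\|\hat b-b\|\lesssim K_b^{-s}(1+\Gamma(\theta)),\qquad\|\hat a-a\|\lesssim K_a^{-s_a}(1+\Gamma(\theta)).$$
With (15) and Markov's inequality, this proves items 2 and 3 of (b). Item 1 follows because, for $d\le2$, the set $\Theta\times[\Delta_0,\bar\Delta]$ is compact and consists of regular pairs.

For (c), run the proof of Proposition 9 with $\theta,\tilde\theta\in\Theta_{\rm iso}$ and $\Delta\in[\Delta_0,\bar\Delta]$. The limit $\eta$ from Lemma 8 has $\alpha$ a multiple of $I$, hence of $a$. The claim in Section 6 then gives the contradiction. The rest of the proof is unchanged. ∎

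## 8. The lower bounds

We perturb Brownian motion in the directions that the transition kernel detects least well. For $d\ge2$ these are divergence-free vector and matrix fields.

Fix a nonzero $\psi\in C_c^\infty((0,1)^d)$, a small $\gamma>0$ and an integer $K$. For $\omega\in\{0,1\}^{(\mathbb Z/K\mathbb Z)^d}$, let
$$\varphi(z)=\sum_{m\in\mathbb Z^d}\omega_m\,(\partial_1^3\psi)(z-m).$$
If $d\ge2$, let $v=(\partial_2\varphi,-\partial_1\varphi,0,\dots,0)$. Let $\Sigma$ be the symmetric matrix with
$$\Sigma_{11}=\partial_2^2\varphi,\qquad\Sigma_{22}=\partial_1^2\varphi,\qquad\Sigma_{12}=\Sigma_{21}=-\partial_1\partial_2\varphi,$$
and all other entries zero. Then $\partial_iv_i=0$ and $\partial_i\Sigma_{ij}=0$.

We use four families. The last two columns define numbers used in Lemma 11.

| Family | $a(x)$ | $b(x)$ | $\epsilon$ | $p$ |
|---|---|---|---|---|
| A ($d\ge2$) | $I+\gamma K^{-s}\Sigma(Kx)$ | $0$ | $\gamma K^{-s}$ | $1$ |
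| B ($d\ge2$) | $I$ | $\gamma K^{-s}v(Kx)$ | $\gamma\Delta^{1/2}K^{-s}$ | $1$ |
| C ($d=1$) | $1+\gamma K^{-s-1}\varphi(Kx)$ | $a'(x)$ | $\gamma K^{-s-1}$ | $1/2$ |
| D ($d=1$) | $1$ | $\gamma K^{-s}\varphi(Kx)$ | $\gamma\Delta^{1/2}K^{-s}$ | $1/2$ |

For small $\gamma$, all these parameters lie in $\Theta_0$. In families A, B and C we have $\mu=1$.

**Lemma 11.** *In each family, and for every starting point, the $\chi^2$ divergence of the lag-$\Delta$ transition law from that of $(I,0)$ is $O(\epsilon^2(1+\Delta K^2)^{-2p})$.*

*Proof.* Rescale time by $\Delta$ and space by $\Delta^{1/2}$, and put $\kappa=\Delta^{1/2}K$. The lag becomes $1$. The generator becomes the Laplacian plus $\epsilon\mathcal E$, where $\mathcal E$ is respectively
$$\Sigma_{ij}(\kappa z)\partial_i\partial_j,\qquad v(\kappa z)\cdot\nabla,\qquad\partial_z\big(\varphi(\kappa z)\,\partial_z\,\cdot\,\big),\qquad\varphi(\kappa z)\partial_z .$$
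Let $h_t(x,z)$ be the rescaled transition density, and let $g_t(z)=(4\pi t)^{-d/2}e^{-|z|^2/(4t)}$.

We first show that
$$|\nabla_z^jh_t(x,z)|\lesssim t^{-j/2}g_{3t/2}(x-z)\qquad(0\le j\le5,\ 0<t\le1). \tag{16}$$
For small $\gamma$, the rescaled coefficients satisfy $0.9I\le a\le1.1I$ and $|b|\le1$. By the exponential martingale inequality in the direction $z-x$, the probability of lying in the ball $B(z,\sqrt t)$ at any given time $r\le t$ is at most
$$\exp\Big(-\frac{(|z-x|-2\sqrt t)_+^2}{4.4\,t}\Big)\lesssim e^{-|z-x|^2/(6t)} .$$
Since $s>5$ and $\kappa\lesssim K$, the forward equation, written in non-divergence form, has coefficients bounded in $C^4$. (In A and B we use that $\Sigma$ and $v$ are divergence-free.) Local boundedness and interior Schauder estimates [15] therefore bound $t^{j/2}|\nabla_z^jh_t(x,z)|$ by a constant times the average of $h$ over $[t/2,t]\times B(z,\sqrt t)$. This proves (16). The same bounds hold for $g_t$.

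Duhamel's formula gives
$$h_1(x,y)-g_1(x-y)=\epsilon\int_0^1\mathcal I_t\,dt,\qquad\mathcal I_t=\int h_t(x,z)\,\mathcal E_zg_{1-t}(z-y)\,dz .$$
Put $m=\min(t,1-t)$. In A and B, the divergence-free property lets us place all the derivatives of $\mathcal E$ on either kernel without differentiating the coefficient. We place them on the kernel whose time is at least $1/2$, at cost $O(1)$. In C and D, each kernel receives at most one derivative, at cost $O(m^{-1/2})$. In all cases the cost is $O(m^{p-1})$.

Each coefficient of $\mathcal E$ is bounded. It also equals $\kappa^{-3}\partial_1^3$ of a bounded function. We may therefore integrate by parts three more times, which by (16) multiplies the bound by $\kappa^{-3}m^{-3/2}$. Convolving the Gaussian bounds gives
$$|\mathcal I_t|\lesssim m^{p-1}\min\{1,(\kappa^2m)^{-3/2}\}\,g_{3/2}(x-y).$$
Integrating in $t$,
$$|h_1(x,y)-g_1(x-y)|\lesssim\epsilon(1+\kappa^2)^{-p}g_{3/2}(x-y).$$
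Since $\int g_{3/2}^2/g_1<\infty$, the lemma follows. ∎

**Proof of Theorem 2(a).** Choose $K=\lceil K_a\rceil$ in A and C, $K=\lceil K_b\rceil$ in B, and $K=\lceil(n\Delta)^{1/(2s+1)}\rceil$ in D. In each case
$$n\epsilon^2(1+\Delta K^2)^{-2p}\le\gamma^2K^d .$$
By Lemma 11 and the chain rule, the Kullback–Leibler divergence of the whole sample from its law under $(I,0)$ is at most $C\gamma^2K^d+C$. The last constant accounts for the initial law in family D.

The Varshamov–Gilbert lemma gives at least $2^{K^d/8}$ vectors $\omega$, including $0$, with pairwise Hamming distances at least $K^d/8$. The bumps have disjoint supports. So the corresponding parameters are separated in $L^2$ by a constant multiple of

* $\gamma K^{-s_a}$ in the coefficient $a$, in families A and C;
* $\gamma K^{-s}$ in the coefficient $b$, in families B, C and D.

Since $K\to\infty$ uniformly on $\mathcal D_n$, Fano's inequality [20, Theorem 2.5] applies for small $\gamma$ and large $n$. It shows that every estimator errs by at least half the separation, with probability at least $1/2$, for some member of the family.

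Families A and C give the bound $\rho_a$. Family B gives $\rho_b$ for $d\ge2$, with $a=I$. For $d=1$, family D gives $(n\Delta)^{-s/(2s+1)}$, and family C gives $K_a^{-s}\ge(\Delta/n)^{s/(2s+5)}$. These are the two terms of $\rho_b$. ∎
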